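\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb}
\title[Nilpotent covers and half of the entropy]{Homological eigenvalues of mapping classes: nilpotent covers and half of the entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{thm}{section}

\newcommand{\al}{\alpha}
\newcommand{\gam}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\begin{abstract}
Let $\psi$ be a mapping class of a surface, or an automorphism of a free group, with dilatation $\lambda>1$. We show that for every prime $p$, there is a finite cover whose deck group is a $p$--group and on whose homology $\psi$ has an eigenvalue outside the unit circle. We also show that there is a finite cover on whose homology $\psi$ has an eigenvalue of modulus strictly greater than $\sqrt{\lambda}$. Thus the homology of finite covers always detects more than half of the entropy.
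\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\pi$ be either a nonabelian free group of finite rank or the fundamental group of a closed orientable surface of genus at least two, and let $\psi\in\Aut(\pi)$. The main examples come from mapping classes of a hyperbolic surface of finite type with a marked point. The {\bf dilatation} of $\psi$ is
\[\lambda(\psi)=\sup_{g\in\pi}\limsup_{n\to\infty}\|\psi^n(g)\|^{1/n},\]
where $\|g\|$ is the least word length of a conjugate of $g$. For a mapping class, $\lambda(\psi)$ is the largest stretch factor of a pseudo-Anosov component (or $1$ if there is none), and $\log\lambda(\psi)$ is the entropy. If $K<\pi$ is a $\psi$--invariant subgroup of finite index, we write $\rho(\psi,K)$ for the spectral radius of $\psi$ on $H_1(K,\bR)$. One always has $1\leq\rho(\psi,K)\leq\lambda(\psi)$. We are interested in which covers satisfy $\rho(\psi,K)>1$, and in how large $\rho(\psi,K)$ can be made.

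In \cite{K}, Koberda proved a dichotomy for mapping classes which act trivially on $H_1(\pi,\bZ)$: either $\rho(\psi,K)>1$ for some finite abelian cover, or the fundamental group of the mapping torus has positive homology gradient and is large. This was evidence for McMullen's conjecture that positive entropy is always visible in the homology of a finite cover. The conjecture has since been proved.

\begin{thm}[Liu \cite{Li}, Hadari \cite{H2}]\label{t:old}
If $\psi$ is a mapping class with $\lambda(\psi)>1$, or a fully irreducible automorphism of a free group, then $\rho(\psi,K)>1$ for some $K$.
\end{thm}

Liu treats all compact orientable surfaces, using the virtual specialness of hyperbolic $3$--manifold groups, and obtains no restriction on the deck group. Hadari treats surfaces with boundary and fully irreducible automorphisms, and obtains a solvable deck group in the pseudo-Anosov and fully irreducible cases. Neither result bounds $\rho(\psi,K)$ from below in terms of $\lambda(\psi)$.

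Our first result says that the first alternative of Koberda's dichotomy holds whenever the entropy is positive, once abelian covers are replaced by nilpotent ones.

\begin{thm}\label{t:p}
Let $\psi\in\Aut(\pi)$ with $\lambda(\psi)>1$, and let $p$ be any prime. Then there is a characteristic subgroup $K<\pi$ such that $\pi/K$ is a finite $p$--group and $\rho(\psi,K)>1$.
\end{thm}

The proof does not use virtual specialness, even for closed surfaces. Abelian covers would not suffice: the Magnus kernel is a noncentral normal subgroup of the mapping class group \cite{CF}, so it contains pseudo-Anosov classes, and these act trivially on the homology of every finite abelian cover (see \cite{K}). Kronecker's theorem gives the following reformulation.

\begin{cor}
Fix a prime $p$. Then $\lambda(\psi)=1$ if and only if all eigenvalues of $\psi$ on $H_1(K,\bC)$ are roots of unity, for every characteristic subgroup $K$ of $p$--power index.
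\end{cor}

Our second result is quantitative.

\begin{thm}\label{t:half}
Let $\psi\in\Aut(\pi)$ with $\lambda(\psi)>1$. Then there is a characteristic subgroup $K<\pi$ of finite index such that
\[\rho(\psi,K)>\sqrt{\lambda(\psi)}.\]
\end{thm}

Both theorems apply to all exponentially growing automorphisms of free groups, reducible or not.

Theorem \ref{t:half} should be compared with McMullen's gap theorem \cite{Mc}, which says that $\sup_K\rho(\psi,K)<\lambda(\psi)$ for a pseudo-Anosov map of a closed surface having a singularity with an odd number of prongs. For such a map we now have
\[\tfrac12\log\lambda(\psi)<\sup_K\log\rho(\psi,K)<\log\lambda(\psi).\]
We do not determine whether $1/2$ is the best universal constant, nor whether the cover in Theorem \ref{t:half} can be taken to be nilpotent.

\section{Acknowledgements}
The proof of Theorem \ref{t:p} builds on several earlier ideas. Deducing largeness from the absence of large eigenvalues is the idea of \cite{K}, and the free quotient in Section \ref{s:large} is constructed as by Howie \cite{Ho}. The cone spanned by the periodic orbits is due to Fried \cite{Fr}. Extremal subgraphs, and the use of nilpotent quotients to break them up, come from Hadari \cite{H1,H2}. Bounding the number of extremal orbits through a cyclotomic factorization, and then looking for a virtual cohomology class which vanishes on them, comes from Liu \cite{Li}; the role of Mahler measure was pointed out by Sun \cite{Su}. Liu also uses the separability of quasiconvex subgroups carried by periodic orbits, as we do in Section \ref{s:half}.

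\section{Reduction to basic automorphisms}
In this section we reduce both theorems to two model cases. Let $r(\psi)$ be the supremum of $\rho(\psi,K)$ over characteristic subgroups of finite index, and let $r_p(\psi)$ be the supremum over those of $p$--power index. We must show that $r_p(\psi)>1$ and $r(\psi)>\sqrt{\lambda(\psi)}$.

Shrinking $K$ does not decrease $\rho(\psi,K)$, since a finite index inclusion is surjective on real homology. Every finite index subgroup contains a characteristic one, and every subnormal subgroup of $p$--power index contains a characteristic one of $p$--power index. We have $r(\psi^n)=r(\psi)^n$, and likewise for $r_p$ and $\lambda$. All three numbers depend only on the outer class of $\psi$; for $r$ and $r_p$, note that suitable equal powers of two representatives differ by conjugation by an element of $K$. We will therefore pass to powers and change representatives freely.

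\begin{lemma}\label{l:compare}
Let $\pi_0\leq\pi'\leq\pi$, where $\psi(\pi_0)=\pi_0$ and $\pi'$ has finite index. Let $\theta:\pi'\to\pi^*$ be a homomorphism with $\theta(\pi_0)=\pi^*$, and suppose that $\theta\psi=\psi^*\theta$ on $\pi_0$ for some $\psi^*\in\Aut(\pi^*)$. Then $r(\psi)\geq r(\psi^*)$. If $\pi'$ is normal of $p$--power index, then also $r_p(\psi)\geq r_p(\psi^*)$.
\end{lemma}
\begin{proof}
Given a characteristic subgroup $K^*<\pi^*$ of finite (or $p$--power) index, choose a characteristic subgroup $K<\pi$ of finite (or $p$--power) index inside $\theta^{-1}(K^*)$. The equivariant surjection $H_1(K\cap\pi_0,\bR)\to H_1(K^*,\bR)$ vanishes on the kernel of the equivariant map $H_1(K\cap\pi_0,\bR)\to H_1(K,\bR)$. So $H_1(K^*,\bR)$ is an equivariant subquotient of $H_1(K,\bR)$.
\end{proof}

We call $\psi$ {\bf basic} if it is induced by a map $f:X\to X$ of one of the following two kinds.
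\begin{enumerate}
\item[(S)] $X$ is a closed orientable surface of genus at least two, and $f$ is an orientation preserving pseudo-Anosov map.
\item[(T)] $X$ is a finite connected graph, and $f$ is a homotopy equivalence which is a train track map with connected Whitehead graphs, whose transition matrix is primitive with Perron eigenvalue greater than $1$.
\end{enumerate}
Recall that $f$ is a {\bf train track map} if $f^n(e)$ is a reduced edge path for every edge $e$ and every $n\geq1$. The {\bf Whitehead graph} at a vertex joins two oriented edges leaving that vertex when the turn they form is crossed by some $f^n(e)$. In case (T) the Perron eigenvalue is $\lambda(\psi)$, and we metrize $X$ so that $f$ stretches each edge uniformly by this factor. Positive powers of basic automorphisms are basic.

\begin{prop}\label{p:reduce}
It suffices to prove Theorem \ref{t:p} for basic automorphisms, and Theorem \ref{t:half} for basic automorphisms such that $\pi\rtimes_\psi\bZ$ is word hyperbolic.
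\end{prop}
\begin{proof}
Suppose first that $\psi$ is induced by a homeomorphism of a compact orientable surface $\Sigma$. After passing to a power, there is an invariant subsurface $\Sigma_0$ on which $\psi$ is pseudo-Anosov with stretch factor $\lambda(\psi)$. If $\Sigma_0$ is closed, we are in case (S). Otherwise, as $\pi$ is residually $p$, there is a characteristic $p$--cover $\Sigma'$ in which every boundary curve of $\Sigma_0$ unwraps with degree at least three. Let $\Sigma_0'$ be a component of the preimage of $\Sigma_0$, and let $X$ be obtained from it by collapsing each boundary circle to a point. A power of $\psi$ lifts to $\Sigma_0'$ and induces a map of type (S) on $X$, with the same stretch factor as that power. The space $\Sigma_0'/\partial\Sigma_0'$ is a quotient of $\Sigma'$ and is homotopy equivalent to a wedge of $X$ and some circles. So the surjection $\pi_1(\Sigma_0')\to\pi_1(X)$ extends to $\pi_1(\Sigma')$, and Lemma \ref{l:compare} applies. In case (S) the mapping torus is hyperbolic by Thurston's theorem.

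Now let $\pi$ be free. Free factors are retracts, so by Lemma \ref{l:compare} we may assume that the growth rate $\lambda(\psi)$ is not attained on any proper free factor with periodic conjugacy class. After passing to a power, represent $\psi$ by a completely split relative train track map of a graph $\Delta$ \cite{BH,FH}. The dilatation is the largest Perron eigenvalue of a stratum, so by our assumption it is the eigenvalue of the top stratum $H$. In the universal cover of $\Delta$, collapse each component of the preimage of the lower strata to a point. We get a tree $T$, on whose oriented edges $\pi$ acts freely, and a $\psi$--equivariant map $F:T\to T$. Each $F^n(e)$ is a reduced path, because edges of $H$ never cancel when an iterated image of an edge of $H$ is tightened.

Let $DF$ send an oriented edge $e$ to the first edge of $F(e)$. Choose $n_0$ such that the map induced by $DF$ on the finite set of $\pi$--orbits of oriented edges is injective on the image of its $n_0$--th iterate. The paths $F(e)$ cross finitely many orbits of turns $(d,d')$, and every turn in a path $F^n(e)$ is the image of one of these turns under an iterate of $DF$. If $DF^{n_0}d'=g\,DF^{n_0}d$ for such a turn and some $g\in\pi$, then $g\neq1$. Let $K$ be a characteristic subgroup of $p$--power index which avoids these finitely many conjugacy classes of elements $g$. Then $DF^nd$ and $DF^nd'$ never lie in one $K$--orbit. Indeed, otherwise this happens for some $n\geq n_0$. The element $g$ then exists by the choice of $n_0$, and $\psi^{n-n_0}(g)\in K$, a contradiction.

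Hence $F$ induces a train track map $\bar f$ of the finite graph $K\backslash T$. The group $\pi_1(K\backslash T)$ is $K/N$, where $N$ is generated by the elements of $K$ which fix a vertex. The endomorphism of $K/N$ induced by $\psi$ is onto, hence an automorphism. The transition graph of $\bar f$ is a finite cover of that of $H$, so its components are strongly connected with the same Perron eigenvalue. After passing to a power they are primitive.

Take the edges of $K\backslash T$ belonging to one component, and glue their ends only as required by the turns which their iterated images cross. This gives a connected graph $X$, and $\bar f$ lifts to a train track map $f$ of $X$ with connected Whitehead graphs. The map $X\to K\backslash T$ is injective on edges, so $\pi_1(X)$ is a free factor of $K/N$. An automorphism which maps a free factor into itself maps it onto itself. Thus $f$ is of type (T), and two applications of Lemma \ref{l:compare} complete the reduction for Theorem \ref{t:p}.

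For Theorem \ref{t:half} there are two cases. Suppose that the stratum $H$ is geometric, as it always is in rank two. Then there is a $\pi_1$--injective map of a compact surface to $\Delta$, which intertwines a pseudo-Anosov map with $\psi$ up to homotopy and carries its unstable lamination to the attracting lamination of $H$ \cite[Part I, \S2]{HM}. In particular the stretch factor is $\lambda(\psi)$. We pass to the orientation cover of this surface if necessary. Its fundamental group is a retract of a finite index subgroup of $\pi$ by M. Hall's theorem, so Lemma \ref{l:compare} returns us to the first paragraph.

Suppose that $H$ is not geometric. Ghosh \cite{Gh} proved that $G=\pi\rtimes_\psi\bZ$ is hyperbolic relative to the mapping tori of the nonattracting subgroup system of the lamination of $H$. For a nongeometric top stratum, this system consists of the nontrivial vertex stabilizers $\pi_v$ of $T$ \cite[Part III, \S1.1]{HM}. The group $G/N$ is the filling of $G$ along the subgroups $K\cap\pi_v$. By the Dehn filling theorem \cite{Os}, if $K$ avoids a further finite set of nontrivial elements, then $G/N$ is hyperbolic relative to virtually cyclic groups, hence hyperbolic. It contains the mapping torus group of $f$. That group therefore contains no $\bZ^2$, and so is hyperbolic by \cite{Br}.
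\end{proof}

\section{The structure of the transition graph}
In this section $\psi$ is basic and $\lambda=\lambda(\psi)$. Write $G=\pi\rtimes\langle t\rangle$, with $t^{-1}gt=\psi(g)$, and let $\phi:G\to\bZ$ be the projection. Let $\tilde f$ be the lift of $f$ to the universal cover $\widetilde X$ with $\tilde fg=\psi(g)\tilde f$.

A {\bf piece} is an edge of $\widetilde X$ in case (T), and a lift of a rectangle of a fixed Markov partition \cite{FLP} in case (S). We orient the edges, or the unstable directions of the rectangles, in a $\pi$--invariant way. Let $\Omega$ be the directed graph whose vertices are the pairs $(R,n)$, with $R$ a piece and $n\in\bZ$. There is an edge from $(R,n)$ to $(R',n+1)$ for each crossing of $R'$ by $\tilde f(R)$, and its {\bf sign} records whether the orientations agree. Directed paths from $(R,0)$ to $(R',n)$ then correspond to crossings of $R'$ by $\tilde f^n(R)$. We call $\phi(R,n)=n$ the {\bf level} of a vertex.

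The group $G$ acts freely on $\Omega$, preserving signs, by $g(R,n)=(\psi^n(g)R,n)$ for $g\in\pi$ and $t(R,n)=(R,n+1)$. The quotient $\gam=G\backslash\Omega$ is the usual transition graph, which is primitive with Perron eigenvalue $\lambda$. We write $x\to y$ if there is a directed path from $x$ to $y$. For a finite signed directed graph $Y$, we write $A_Y$ for its signed adjacency matrix and $\rho(Y)$ for the spectral radius of $A_Y$.

\begin{lemma}\label{l:omega}
The following hold.
\begin{enumerate}
\item $\Omega$ is connected.
\item If $x\to y$, the directed path is unique. We write $\eps(x,y)$ for the product of its signs.
\item If $x\to y$, $x\to y'$, $x'\to y$ and $x'\to y'$, then
\[\eps(x,y)\eps(x,y')\eps(x',y)\eps(x',y')=1.\]
\item If $G'<G$ has finite index, then $\rho(G'\backslash\Omega)\leq r(\psi)$. If $G'$ is normal of $p$--power index, then $\rho(G'\backslash\Omega)\leq r_p(\psi)$.
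\item There is an element $w\in G$ with $\phi(w)>0$ which preserves a bi--infinite directed path $L$, such that no positive power of $w$ preserves any other such path.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It suffices to connect the vertices of one level. In case (T), two edges which are adjacent in a Whitehead graph of $\widetilde X$ are crossed by a common path $\tilde f^n(e)$, and the Whitehead graphs are connected. In case (S), suppose that two rectangles share a stable arc. Fix a periodic orbit contained in the interiors of the rectangles. Its unstable leaves are dense in $X$, so some interior point of the arc has a backward iterate in the interior of a rectangle $R''$. An iterate of $R''$ then crosses both rectangles. A shared unstable arc is treated in the same way, using forward iterates.

(2) A reduced path in a tree crosses an edge at most once. In case (S), a nonsingular unstable leaf in $\widetilde X$ meets a nonsingular stable leaf at most once.

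(3) In case (T), push the four edges forward to a common level. Then $x,x'$ become oriented segments of a tree, and $y,y'$ become subsegments of their intersection. The orientations of the two segments agree everywhere on this intersection or nowhere. In case (S), represent $(R,n)$ by $\tilde f^{-n}(R)$. Choose oriented nonsingular unstable leaves through $x,x'$, and distinct co--oriented nonsingular stable leaves through $y,y'$. Each of the former crosses each of the latter once. The product $\eps(x,y)\eps(x,y')$ equals $1$ exactly when just one of the two co--orientations points into the region between the stable leaves. The same is true for $x'$.

(4) The group $G'$ contains some $K\rtimes\langle t^m\rangle$, with $K$ characteristic of finite (or $p$--power) index in $\pi$. Eigenvectors pull back to covering graphs, and passing from $K\rtimes\langle t\rangle$ to $K\rtimes\langle t^m\rangle$ only multiplies eigenvalues by roots of unity. So it suffices to consider the signed transition matrix $A$ of the lift $f_K$ of $f$ to $K\backslash\widetilde X$. In case (T), $A$ gives the action on $1$--chains. The quotient by $H_1$ embeds in the $0$--chains, on which the powers of $f_K$ are bounded. In case (S), closed paths of length $n$ correspond bijectively to fixed points of $f_K^n$, with a bounded number of exceptions coming from the boundaries of the rectangles. The index of the fixed point is minus the sign of the path. The Lefschetz formula gives $\tr A^n=\tr(\psi^n|H_1(K,\bR))+O(1)$. In both cases the spectral radius of $A$ is at most $\rho(\psi,K)$.

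(5) A bi--infinite directed path is an itinerary of a unique point of $\widetilde X$; in case (T) we use only its forward half. If the path is preserved by $t^mh$, with $m>0$ and $h\in\pi$, then the point is fixed by $h^{-1}\tilde f^m$. So two paths with a common such symmetry determine either the same point, or the endpoints of a nontrivial periodic Nielsen path. There are no such Nielsen paths in case (S) \cite{JG}. In case (T) they have only finitely many endpoints in $X$, since there are finitely many indivisible ones \cite[\S4.2]{BFH}. Choose a periodic point which is not such an endpoint and whose orbit avoids the boundaries of the pieces. A lift of this point has a unique forward itinerary, and we let $L$ be its periodic extension.
\end{proof}

\section{Large groups}\label{s:large}
In this section we prove the form of the largeness alternative which we need. We will twice use Boyd's theorem \cite{Bo}: if $P$ is a nonzero integral Laurent polynomial in several variables and $\log|P|$ has mean zero on the unit torus, then $P$ is, up to sign, a monomial times a product of cyclotomic polynomials evaluated at monomials.

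\begin{lemma}\label{l:large}
Suppose that $r_p(\psi)=1$. After replacing $\psi$ by a power, $\psi$ is unipotent on $H_1(\pi,\bZ)$, and a normal subgroup of $p$--power index in $G=\pi\rtimes_\psi\bZ$ surjects to a nonabelian free group.
\end{lemma}
\begin{proof}
By Kronecker's theorem we may assume that $\psi$ is unipotent. There is then a $\psi$--invariant surjection $\al:\pi\to\bZ$. The module $M=H_1(\ker\al,\bQ)$ is finitely generated over $\bQ[z^{\pm1}]$, and has positive rank because $\chi(\pi)<0$. Let $P(z,u)$ be the characteristic polynomial of $\psi$ on $M$ modulo torsion. Its coefficients lie in $\bZ[z^{\pm1}]$, since $\psi$ preserves the integral homology and this ring is integrally closed.

For $q$ a power of $p$, the space $M/(z^q-1)M$ embeds equivariantly in $H_1(\al^{-1}(q\bZ),\bQ)$. So the roots of $P(\zeta,u)$ lie in the closed unit disk whenever $\zeta^q=1$, and by density whenever $|\zeta|=1$. By Jensen's formula, Boyd's theorem applies to $P$. Hence some eigenvalue $\mu$ of $\psi$ satisfies $\mu^m=z^e$, with $m\geq1$. Conjugation by $g\in\pi$ acts on $M$ as $z^{\al(g)}$. After replacing $\psi$ by a suitable representative of $\psi^m$, the cokernel of $\psi-1$ on $M$ therefore has positive rank. Extend $\al$ to $\xi:G\to\bZ$ by $\xi(t)=0$. The module $H_1(\ker\xi,\bQ)$ contains this cokernel, so it too has positive rank.

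Consider the infinite cyclic cover, determined by $\xi$, of a finite presentation complex of $G$. By the universal coefficient theorem over $\bQ[z^{\pm1}]$, it carries a finitely supported integral $1$--cocycle $c$ which is nonzero on some loop. Let $B$ be a finite subcomplex containing this loop, the support of $c$, and all $2$--cells meeting the support. For a large power $q$ of $p$, two distant translates of $B$ embed disjointly in the $q$--fold cyclic cover. Let $c_1,c_2$ be the resulting cocycles there. No $2$--cell meets both supports, so sending each edge $e$ to $x_1^{c_1(e)}x_2^{c_2(e)}$ defines a homomorphism from $\xi^{-1}(q\bZ)$ to the free group on $x_1,x_2$. Its image contains conjugates of nontrivial powers of both generators, and so is free and nonabelian.
\end{proof}

\section{Nilpotent covers}
In this section we prove Theorem \ref{t:p}. The main step shows that if there were no large eigenvalues, then finitely many periodic orbits would account for the homology of all $p$--covers of the mapping torus.

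\begin{prop}\label{p:span}
Let $\psi$ be basic and unipotent on $H_1(\pi,\bZ)$, and suppose that $r_p(\psi)=1$. Then there is a finite set $S\subset G$ such that for every normal subgroup $G'<G$ of $p$--power index, $H_1(G',\bQ)$ is spanned by elements of $G'$ which are conjugate in $G$ to powers of elements of $S$.
\end{prop}

We keep these hypotheses until the proposition is proved. Fix $G'$ and put $\gam'=G'\backslash\Omega$. This is a connected finite cover of $\gam$, so it is strongly connected. The letter $U$ will range over the normal subgroups of $p$--power index in $G$ which lie in $G'$. A {\bf cycle} is an embedded directed circle.

Let $Y\subset\gam'$ be a strongly connected subgraph with at least one edge. Write $Y_U$ for its preimage in $U\backslash\Omega$, and $h:\pi_1(Y)\to G'$ for the natural homomorphism. We call $Y$ {\bf tame} if $\rho(Y_U)\leq1$ for all $U$. By Lemma \ref{l:omega}(4), $\gam'$ is tame.

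Call $\xi\in H^1(Y,\bZ)$ {\bf admissible} if for every $j$ there is a $U$ such that $\xi$ vanishes modulo $p^j$ on $h^{-1}(U)$. The admissible classes form a group. It contains the pullback of every homomorphism $G'\to\bZ$, and in particular $\phi$, which gives the length of a cycle. Let $\Lambda$ be the dual lattice of this group. The classes of the cycles of $Y$ generate a polyhedral cone in $\Lambda\otimes\bR$. The cone has full dimension because cycles span $H_1(Y,\bR)$, and $\phi$ is positive on it away from the origin.

\begin{lemma}\label{l:rank}
If $Y$ is not a cycle, then $\Lambda$ has rank at least two.
\end{lemma}
\begin{proof}
There are closed directed paths $a,b$ at one vertex with different first edges. The paths $ab$ and $ba$ are distinct, so $h(a)$ and $h(b)$ do not commute, by Lemma \ref{l:omega}(2). Let $\{\gamma_c(\pi)\}$ be the lower central series. Its intersection is trivial, and each $G/\gamma_c(\pi)$ is torsion--free nilpotent because $\psi$ is unipotent. For large $c$, the image $N$ of $\pi_1(Y)$ in $G/\gamma_c(\pi)$ is therefore nonabelian and torsion--free nilpotent, so that $b_1(N)\geq2$.

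Subgroups of finitely generated nilpotent groups are separable. So any homomorphism $N\to\bZ/p^j\bZ$ factors through the image of $N$ in a finite quotient of $G/\gamma_c(\pi)$, and hence through its image in the Sylow $p$--factor of that quotient. Thus every homomorphism $N\to\bZ$ gives an admissible class.
\end{proof}

Let $\ell$ be an extremal ray of the cone, and let $Y_\ell$ be the union of the cycles with class in $\ell$. Choose an admissible class $\xi_\ell$ which is nonnegative on the cone and vanishes there exactly on $\ell$. We represent it by an integral cocycle which is nonnegative on every edge. To do so, correct any representative by the coboundary of the function giving the least weight of a directed path from a base vertex. The components of $Y_\ell$ are then the strongly connected components, having at least one edge, of the subgraph on which this cocycle vanishes. In particular every cycle of $Y_\ell$ has class in $\ell$. By Lemma \ref{l:rank}, $Y_\ell\neq Y$ unless $Y$ is a cycle.

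We can now define a set of cycles $\mC(Y)$ by induction on the number of edges. If $Y$ is a cycle, put $\mC(Y)=\{Y\}$. Otherwise, let $\mC(Y)$ be the union of the sets $\mC(Z)$, over all components $Z$ of all the graphs $Y_\ell$. Note that $\mC(Y)$ contains a cycle on every extremal ray.

\begin{lemma}\label{l:degree}
If $Y$ is tame, then the total length of the cycles in $\mC(Y)$ is at most the degree in $u$ of $\det(I-uA_Y)$.
\end{lemma}
\begin{proof}
We use induction, the case of a cycle being clear. Choose cocycles representing a basis of the admissible classes. Each edge then has a weight in $\Lambda$, and each unitary character $z$ of $\Lambda$ gives a twisted matrix $A_{Y_U}(z)$. If $z$ has $p$--power order, then the twist becomes a coboundary on $Y_{U'}$ for some $U'\leq U$, so the eigenvalues of $A_{Y_U}(z)$ are eigenvalues of $A_{Y_{U'}}$. By density, $A_{Y_U}(z)$ has spectral radius at most $1$ for every $z$.

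We first show that the components of $Y_\ell$ are tame. Weight each edge $e$ of $Y_U$ by its sign times $\zeta^{\xi_\ell(e)}$. The resulting matrix $B(\zeta)$ is a polynomial in $\zeta$, with spectral radius at most $1$ when $|\zeta|=1$. By the maximum principle, $\tr B(0)^n$ is bounded in $n$, so $B(0)$ has spectral radius at most $1$. This matrix is block triangular, and for each component $Z$ of $Y_\ell$ it has $A_{Z_U}$ as a diagonal block. So $Z$ is tame.

Now let $P(z)=\det(I-A_Y(z))\in\bZ[\Lambda]$. This is a signed sum over the families of disjoint cycles of $Y$. So $P$ is supported in the cone, and its part of lowest $\phi$--degree is $1$. Multiplying $z$ by the character $e^{i\theta\phi}$ replaces $P(z)$ by $\det(I-e^{i\theta}A_Y(z))$. Jensen's formula in $\theta$ shows that $\log|P|$ has mean zero. Boyd's theorem and a comparison of lowest degree parts give
\[P=\prod_iP_i(h_i),\qquad h_i\in\Lambda,\quad\phi(h_i)>0,\]
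where each $P_i$ is a cyclotomic polynomial normalized by $P_i(0)=1$. Considering Newton polytopes, we see that each $h_i$ lies in the cone.

On polynomials supported in the cone, discarding the terms outside an extremal ray $\ell$ is a ring homomorphism. It sends $P$ to $\det(I-A_{Y_\ell}(z))$, which is therefore the product of the factors with $h_i\in\ell$. Different rays use different factors. Substituting $u^{\phi(x)}$ for each $x\in\Lambda$, we find that
\[\prod_\ell\ \prod_{Z\subset Y_\ell}\det(I-uA_Z)\quad\text{divides}\quad\det(I-uA_Y).\]
The lemma follows by applying the inductive hypothesis to each $Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:span}]
Let $d$ be the number of vertices of $\gam$. Let $S$ contain a representative in $G$ of each closed directed path in $\gam$ of length at most $d$.

The set $\mC(\gam')$ is invariant under $G/G'$, since its definition involves no choices. By Lemma \ref{l:degree}, its total length is at most $d\,[G:G']$. Suppose that $\gamma\in\mC(\gam')$ has length $n$ and stabilizer of order $k$. The orbit of $\gamma$ has total length $[G:G']\,n/k$, so $n/k\leq d$. The stabilizer rotates $\gamma$ freely, so $\gamma$ projects to the $k$--th power of a closed path of length $n/k$. Thus $\gamma$ represents a conjugate of a power of an element of $S$.

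A homomorphism $G'\to\bZ$ is admissible. If it vanishes on $\mC(\gam')$, then it vanishes on every extremal ray, and hence on $\pi_1(\gam')$. Since $\Omega$ is connected, $\pi_1(\gam')$ surjects to $G'$, and the homomorphism is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:p}]
By Proposition \ref{p:reduce} we may assume that $\psi$ is basic. Suppose that $r_p(\psi)=1$. Pass to the power given by Lemma \ref{l:large}, let $G_1\to F$ be the resulting surjection to a nonabelian free group, and let $S$ be as in Proposition \ref{p:span}. There is a finite set $S_1\subset G_1$ such that every element of $G_1$ which is conjugate in $G$ to a power of an element of $S$ is conjugate in $G_1$ to a power of an element of $S_1$.

Choose a normal subgroup $F'<F$ of $p$--power index $n$, such that every nontrivial element in the image of $S_1$ has order at least $|S_1|$ in $F/F'$. If $g\in F$ has order $m$ in $F/F'$, then the conjugates of powers of $g$ lying in $F'$ span a subspace of $H_1(F',\bQ)$ of dimension at most $n/m$. So the elements coming from $S_1$ span a subspace of dimension at most $n$, whereas $F'$ has rank at least $n+1$. Hence some nonzero homomorphism $F'\to\bZ$ kills all of them.

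Let $G'$ be the normal core in $G$ of the preimage of $F'$. It has $p$--power index, and its image in $F'$ has finite index. The composition $G'\to F'\to\bZ$ is therefore nonzero, which contradicts Proposition \ref{p:span}.
\end{proof}

\section{Half of the entropy}\label{s:half}
In this section we prove Theorem \ref{t:half}. We construct a family of closed paths of positive sign whose growth rate exceeds $\sqrt\lambda$, and a cohomology class on a finite cover which singles them out. The family consists of words in two kinds of letters. The first kind gives a growth rate just below $\sqrt\lambda$, and the second provides shortcuts which raise it past $\sqrt\lambda$.

By Proposition \ref{p:reduce} we assume that $\psi$ is basic and that $G$ is hyperbolic. Then $G$ acts properly and cocompactly on a CAT(0) cube complex, by \cite{BW} in case (S) and \cite{HW} in case (T). By Agol's theorem \cite{Ag}, every quasiconvex subgroup of $G$ is therefore {\bf separable}, that is, an intersection of finite index subgroups.

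Give $\Omega$ its undirected path metric $d$, and write $(x\cdot y)_z$ for the Gromov product. Fix $\delta\geq1$ such that geodesic triangles are $\delta$--thin in the tripod sense and
\[(x\cdot y)_z\geq\min\{(x\cdot x')_z,(x'\cdot y)_z\}-\delta\]
for all $x,x',y,z$. The level is $1$--Lipschitz, so directed paths are geodesics.

Let $w$ and $L$ be as in Lemma \ref{l:omega}(5). Fix a vertex $o\in L$ of level zero, and identify $g\in G$ with $go$. We write $|g|=d(1,g)$, and we omit the base point $1$ from Gromov products. Squaring $w$, we may assume that $\eps(1,w)=1$. Call $g$ {\bf positive} if $1\to g$. Positive elements form a monoid and satisfy $|g|=\phi(g)$. Since $\gam$ is primitive, there are $c>0$ and $j_0$ such that at least $c\lambda^j$ positive elements have level $j$, for every $j\geq j_0$.

\begin{lemma}\label{l:sync}
Given $C$, for all large $n$ every directed path which passes within $C$ of both $w^{-n}$ and $w^n$ passes through $1$.
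\end{lemma}
\begin{proof}
Otherwise, by hyperbolicity and local finiteness, a limit of counterexamples is a bi--infinite directed path other than $L$, contained in some bounded neighborhood of $L$. This neighborhood has at most $B$ vertices on each level, for some $B$. By Lemma \ref{l:omega}(2) it contains at most $B^2$ bi--infinite directed paths. They are permuted by $w$, which contradicts Lemma \ref{l:omega}(5).
\end{proof}

\begin{lemma}\label{l:wall}
There are a set $\fh$ of vertices of $\Omega$, a quasiconvex subgroup $Q<G$ preserving $\fh$, and a constant $\kappa_0$ such that:
\begin{enumerate}
\item There are finitely many $Q$--orbits of edges with exactly one end in $\fh$.
\item $(w^n\cdot q)\leq\kappa_0$ for all $n\in\bZ$ and $q\in Q$.
\item If $(w^n\cdot g)>\kappa_0$, then $g\in\fh$ when $n>0$, and $g\notin\fh$ when $n<0$.
\end{enumerate}
\end{lemma}
\begin{proof}
After subdividing the cube complex, $w$ has a combinatorial axis \cite{Hag}. Map the vertices of $\Omega$ equivariantly to those of the complex, sending $o$ to the axis. This map is a quasi--isometry. Take a hyperplane crossed by the axis. Let $Q$ be the stabilizer of the half--space containing the forward end of the axis, and let $\fh$ be the preimage of that half--space. The hyperplane is convex and $Q$ acts cocompactly on it. This gives quasiconvexity and (1).

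The axis crosses the hyperplane only once. So $w^n\in\fh$ and $w^{-n}\notin\fh$ for large $n$, and $Q\cap\langle w\rangle=1$. If the products in (2) were unbounded, infinitely many powers of $w$ would lie within a fixed distance of $Q$. Two of them would lie in one coset $Qg$, which is impossible.

Every point $y$ of a geodesic from $w^n$ to $g$ satisfies $(w^n\cdot y)\geq(w^n\cdot g)$. If the latter number is large, then $|n|$ is large, and by (1) and (2) the geodesic contains no edge with exactly one end in $\fh$. Enlarging $\kappa_0$ gives (3).
\end{proof}

\subsection*{The letters}
We make the following choices, in order.

Only boundedly many elements $s$ of a given level have $s$ or $s^{-1}$ within $\delta$ of $L$. Fix a positive $s$ for which neither is. If $v=sv's$ with $v'$ positive, then thinness of triangles gives
\begin{equation}\label{e:s}
(v\cdot w^n)\leq|s|\quad\text{and}\quad(v^{-1}\cdot w^{-n})\leq|s|\qquad(n\geq0).
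\end{equation}

Put $\kappa=\max\{\kappa_0,|s|+\delta\}$ and $\kappa'=\kappa+2\delta$, and fix an integer $D>10\kappa'$. As $G$ is residually finite, we may replace $Q$ by a finite index subgroup whose nontrivial elements have length at least $D$. Let $W=w^n$, where $n$ is so large that $\ell=|W|\geq D$ and Lemma \ref{l:sync} holds with $C=D+\delta$.

For each large $j$, consider the elements $v=sv's$ of level $j$ with $v'$ positive. A greedy choice gives at least $c'\lambda^j$ of them which are pairwise at least $D$ apart, and whose inverses are pairwise at least $D$ apart. Here $c'>0$ does not depend on $j$. Let $V$ be the union of these sets over finitely many large multiples $j>\ell$ of $D$, using enough values of $j$ that
\begin{equation}\label{e:V}
c\lambda^{-4\ell}\sum_{v\in V}\lambda^{-\phi(v)}\geq2.
\end{equation}

Finally, fix an integer $a\geq2\max\phi(V)+j_0$, and let $U$ be the set of all positive elements of level $a$.

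To each index $i\in U\sqcup V$ we attach two {\bf ports}, an {\bf exit} $y_i$ and an {\bf entrance} $x_i$:
\[y_u=uW^2,\quad x_u=u^{-1}W^{-2}\quad(u\in U),\qquad y_v=v^{-1},\quad x_v=v\quad(v\in V).\]
Each port of $i$ is joined to $1$, in one direction or the other, by a directed path of sign $\eps_i=\eps(1,i)$. For a port $z$, put $W_z=W$ if $z$ is an exit and $W_z=W^{-1}$ if it is an entrance. Put $\al_i=y_iW$ and $\beta_i=x_iW^{-1}$. The {\bf letters} are the elements $b_i=\al_i\beta_i^{-1}$, so that
\[b_u=uW^6u,\qquad b_v=v^{-1}W^2v^{-1}.\]
Let $B^+$ be the monoid they generate.

\begin{lemma}\label{l:ports}
Let $z$ be a port, and let $z'$ be either $1$ or another port. Then $d(z,z')\geq D$ and $(z'\cdot zW_z)_z\leq\kappa$.
\end{lemma}
\begin{proof}
Distinct levels among these points differ by at least $D$, and the ports of $V$ on a single level were chosen $D$ apart. Suppose that $d(uW^2,u'W^2)<D$ with $u,u'\in U$. The path $1\to u'W^2$ passes within $D+\delta$ of $u$ and of $uW^2$, so it passes through $uW$ by Lemma \ref{l:sync}. Its vertex on that level is $u'W$, so $u=u'$. The entrances $x_u$ are treated in the same way.

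For the second claim, let $z=y$ be an exit; entrances are handled by reversing all arrows. We have $(1\cdot yW)_y=0$ if $y=y_u$, and $(1\cdot yW)_y\leq|s|$ by \eqref{e:s} if $y=y_v$. Therefore
\[\min\{(z'\cdot yW)_y,(z'\cdot1)_y\}\leq\kappa.\]
If $y=y_v$ and $\phi(z')>0$, then $y\to1\to z'$, so $(z'\cdot1)_y=|y|>\kappa$ and we are done. In all other cases $\phi(z')-\phi(y)\leq|\phi(y)|-|\phi(z')|$. Using $d(z',yW)\geq\phi(y)+\ell-\phi(z')$, we get
\[2(z'\cdot yW)_y\leq d(y,z')+\phi(z')-\phi(y)\leq d(y,z')+|y|-|z'|=2(z'\cdot1)_y,\]
and again we are done.
\end{proof}

\subsection*{A quasiconvex subgroup}
Let $J$ be the subgroup generated by the letters $b_i$ and the subgroups $\al_iQ\al_i^{-1}$. A {\bf syllable} is an expression
\[\sigma=zW_z\,q\,W_{z'}^{-1}z'^{-1},\]
where $z,z'$ are ports of the same index, $q\in Q$, and $q\neq1$ if $z=z'$. The syllables generate $J$. Two adjacent syllables merge or cancel if the last port of one is the first port of the next. So every nontrivial $g\in J$ is a {\bf reduced} product $\sigma_1\cdots\sigma_k$, meaning that $z_j'\neq z_{j+1}$ for all $j$. We divide it into {\bf factors} as follows, omitting any $q_j$ equal to $1$:
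\[g=z_1\cdot W_{z_1}\cdot q_1\cdot W_{z_1'}^{-1}\cdot(z_1'^{-1}z_2)\cdot W_{z_2}\cdot q_2\cdots W_{z_k'}^{-1}\cdot z_k'^{-1}.\]

Let $1=g_0,g_1,\ldots$ be the partial products. By Lemmas \ref{l:wall}(2) and \ref{l:ports}, we have $d(g_{j-1},g_j)\geq D$ and $(g_{j-1}\cdot g_{j+1})_{g_j}\leq\kappa$. (When $q_j$ is omitted, the two powers of $W$ which meet are equal, and the product there is zero.) It follows that
\begin{equation}\label{e:chain}
(g_i\cdot g_m)_{g_j}\leq\kappa'\qquad(i<j<m).
\end{equation}
Indeed, induction on $j-i$ gives $(g_i\cdot g_{j-1})_{g_j}\geq D-\kappa-\delta$ and $(g_i\cdot g_{j+1})_{g_j}\leq\kappa+\delta$. Symmetrically, $(g_m\cdot g_{j+1})_{g_j}\geq D-\kappa-\delta$, and one more use of hyperbolicity gives \eqref{e:chain}.

Consequently, if we cut the sequence of factors at $m$ places, then
\begin{equation}\label{e:cut}
|g|\geq(\text{the sum of the lengths of the resulting subproducts})-2m\kappa'.
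\end{equation}
In particular, $|g|$ is at least half the total length of its factors. Since $Q$ is finitely generated and undistorted, so is $J$. Hence $J$ is quasiconvex, and therefore separable. We also see that the letters $b_i$ freely generate a free group.

\begin{lemma}\label{l:sign}
If $g\in B^+$ is positive, then $\eps(1,g)=1$.
\end{lemma}
\begin{proof}
Write $g=b_{i_1}\cdots b_{i_k}$, which is a reduced product. By \eqref{e:chain}, the geodesic $1\to g$ passes within $\kappa'+\delta$ of all the partial products of factors. By Lemma \ref{l:sync}, it passes through each of the points
\[b_{i_1}\cdots b_{i_{j-1}}\al_{i_j}=b_{i_1}\cdots b_{i_j}\beta_{i_j}.\]
It meets them in order, as their lengths increase by \eqref{e:chain}. So the path is a concatenation of translates of paths $1\to\al_{i_1}$, $\beta_{i_j}\to\al_{i_{j+1}}$ and $\beta_{i_k}\to1$. It suffices to show that these have signs $\eps_{i_1}$, $\eps_{i_j}\eps_{i_{j+1}}$ and $\eps_{i_k}$.

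For $v\in V$ we have $\phi(\al_v)<0<\phi(\beta_v)$. So $i_1,i_k\in U$, and no two consecutive indices lie in $V$. For $u\in U$ we have $\beta_u\to1\to\al_u$, and both paths have sign $\eps_u$. This settles every case not involving $V$. For a path $\beta_v\to\al_u$, apply Lemma \ref{l:omega}(3) with initial points $\beta_v,1$ and terminal points $v,\al_u$. For a path $\beta_u\to\al_v$, apply it with initial points $\beta_u,v^{-1}$ and terminal points $1,\al_v$. In both cases the sign is $\eps_u\eps_v$.
\end{proof}

\begin{lemma}\label{l:count}
Let $N_n$ be the number of positive elements of $B^+$ of level $n$. Then $\limsup N_n^{1/n}>\sqrt\lambda$.
\end{lemma}
\begin{proof}
Choose $v_1,\ldots,v_{k-1}\in V$, put $v_0=v_k=1$, and let $m=\sum\phi(v_j)$. For $1\leq j\leq k$, choose $u_j=v_{j-1}u_j'v_j\in U$ with $u_j'$ positive. There are at least $c^k\lambda^{ka-2m}$ ways to choose the $u_j$. The element
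\[b_{u_1}b_{v_1}b_{u_2}\cdots b_{v_{k-1}}b_{u_k}=u_1W^6(u_1v_1^{-1})W^2(v_1^{-1}u_2)W^6\cdots W^6u_k\]
is positive, and its level is at most $k(2a+8\ell)-2m$. Different choices give different elements. Summing over the $v_j$ and using \eqref{e:V}, we obtain
\[\sum_{n\leq k(2a+8\ell)}N_n\lambda^{-n/2}\geq(c\lambda^{-4\ell})^k\Big(\sum_{v\in V}\lambda^{-\phi(v)}\Big)^{k-1}\geq c\lambda^{-4\ell}\,2^{k-1}.\]
The left side thus grows exponentially in $k$, which proves the lemma.
\end{proof}

\subsection*{A virtual cohomology class}
It remains to isolate these paths homologically.

\begin{lemma}\label{l:class}
There are a finite index subgroup $G'<G$ containing $J$ and a homomorphism $\eta:G'\to\bZ$, such that a positive element $g\in G'$ satisfies $\eta(g)=\phi(g)$ if and only if $g\in B^+$.
\end{lemma}
\begin{proof}
Each set $J\al_i$ is a union of cosets $hQ$. Define a function on the vertices of $\Omega$ by
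\[\Theta(x)=\sum_i\phi(b_i)\sum_{hQ\subset J\al_i}\big(\mathbf{1}_{h\fh}(x)-\mathbf{1}_{h\fh}(1)\big).\]
By Lemma \ref{l:wall}(1) the sum is finite, and the coboundary $d\Theta$ is $J$--invariant and supported on finitely many $J$--orbits of edges. In particular, $\Theta$ restricts to a homomorphism on $J$.

We first compute this homomorphism. Every coset in $J\al_i$ has a representative $h=\sigma_1\cdots\sigma_k\,zW_z$, where the product of syllables is reduced or empty, $z$ is a port of $i$, and $z\neq z_k'$ if $k\geq1$. The estimate \eqref{e:chain} holds for this expression too, and gives $(h^{-1}\cdot W_z^{-1})\geq\ell-\kappa'>\kappa_0$. By Lemma \ref{l:wall}(3), we have $1\in h\fh$ exactly when the final port $z$ is an entrance.

Let $\sigma$ be a syllable of index $i_0$, with ports $z_0,z_0'$ and middle term $q$. We have $\sigma\in h\fh$ exactly when $1\in\sigma^{-1}h\fh$. Multiplying $h$ on the left by $\sigma^{-1}$ and reducing leaves the final port unchanged, unless $k=0$ and $z=z_0$, in which case it becomes $z_0'$. So at most one term contributes to $\Theta(\sigma)$. We get $\phi(b_{i_0})$ if $\sigma$ runs from an exit to an entrance, $-\phi(b_{i_0})$ in the opposite case, and $0$ if $z_0=z_0'$. In every case
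\[\Theta(\sigma)=\phi(\sigma)-\phi(q).\]

It follows that $\Theta=\phi$ on $B^+$. Now let $g\in J\setminus B^+$. Call a factor of $g$ bad if it is one of the $q_j$, or if it is one of the terms $W_{z_j}$, $W_{z_j'}^{-1}$ and equals $W^{-1}$. There are $m\geq1$ bad factors. Each has length at least $D$ and contributes at most $0$ to $\Theta(g)$. Each maximal block of the other factors contributes its value under $\phi$, which is at most its length. Cutting on both sides of each bad factor, \eqref{e:cut} gives
\[|g|\geq\Theta(g)+m(D-4\kappa')>\Theta(g).\]
In particular, $\Theta(g)\leq|g|$ on all of $J$.

Let $Z$ be a bounded neighborhood of $J$ in $\Omega$ which is a connected subgraph and contains the support of $d\Theta$. Since $\Theta$ is Lipschitz, there is a $C\geq1$ such that
\[\Theta(y)-\Theta(x)\leq d(x,y)+C\]
for all vertices $x,y\in Z$. By separability, there is a finite index subgroup $G'\geq J$ which contains no element of $G\setminus J$ below a prescribed length. We may thus arrange that the translates $gZ$, for $gJ\in G'/J$, are pairwise more than $2C$ apart. The cochain $\omega=\sum_{gJ\in G'/J}g\cdot d\Theta$ is $G'$--invariant and sums to zero around every loop. Summing it along a path from $1$ to $g$ defines a homomorphism $\eta:G'\to\bZ$. Using paths in $Z$, we see that $\eta=\Theta$ on $J$.

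Let $g\in G'\setminus J$, and take a geodesic from $1$ to $g$. List its vertices which lie in translates of $Z$, and group them into maximal runs lying in a single translate. There are $m+1$ runs, with $m\geq1$. On the subpath spanned by a run, the sum of $\omega$ is at most the length plus $C$. Each of the $m$ gaps between runs is longer than $2C$, and $\omega$ vanishes on it. Hence
\[\eta(g)<|g|+(m+1)C-2mC\leq|g|.\]

We have shown that $\eta=\phi$ on $B^+$, and that $\eta(g)<|g|$ on $G'\setminus B^+$. As $|g|=\phi(g)$ for positive $g$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:half}]
Let $G'$ and $\eta$ be as in Lemma \ref{l:class}. Represent $\phi-\eta$ by an integral cocycle $\xi$ on the finite graph $G'\backslash\Omega$. Let $A(\zeta)$ be the adjacency matrix in which each edge $e$ is weighted by its sign times $\zeta^{\xi(e)}$. If $\zeta$ is a root of unity, then the eigenvalues of $A(\zeta)$ are eigenvalues of the signed adjacency matrix of $G''\backslash\Omega$, where $G''$ is the kernel of $\zeta^{\phi-\eta}$. By Lemma \ref{l:omega}(4) and continuity, $A(\zeta)$ has spectral radius at most $r(\psi)$ whenever $|\zeta|=1$. Unitary triangularization then gives
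\[\|A(\zeta)^n\|\leq C_1n^{C_2}\,r(\psi)^n\qquad(n\geq1),\]
with constants independent of $\zeta$.

The diagonal entry of $A(\zeta)^n$ at the image of $o$ is
\[\sum_g\eps(1,g)\,\zeta^{\phi(g)-\eta(g)},\]
where the sum runs over the positive elements $g\in G'$ of level $n$. By Lemmas \ref{l:class} and \ref{l:sign}, its mean over the unit circle is $N_n$. Lemma \ref{l:count} now gives
\[r(\psi)\geq\limsup_{n\to\infty}N_n^{1/n}>\sqrt\lambda.\]
By the definition of $r(\psi)$, some characteristic subgroup $K$ of finite index satisfies $\rho(\psi,K)>\sqrt\lambda$.
\end{proof}

\begin{thebibliography}{BFH}
\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem[BW]{BW} N. Bergeron and D. Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. 134 (2012).
\bibitem[BFH]{BFH} M. Bestvina, M. Feighn and M. Handel, \emph{The Tits alternative for $\Out(F_n)$ I}, Ann. of Math. 151 (2000).
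\bibitem[BH]{BH} M. Bestvina and M. Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. 135 (1992).
\bibitem[Bo]{Bo} D. Boyd, \emph{Kronecker's theorem and Lehmer's problem for polynomials in several variables}, J. Number Theory 13 (1981).
\bibitem[Br]{Br} P. Brinkmann, \emph{Hyperbolic automorphisms of free groups}, Geom. Funct. Anal. 10 (2000).
\bibitem[CF]{CF} T. Church and B. Farb, \emph{Infinite generation of the kernels of the Magnus and Burau representations}, Algebr. Geom. Topol. 10 (2010).
\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).
\bibitem[FH]{FH} M. Feighn and M. Handel, \emph{The recognition theorem for $\Out(F_n)$}, Groups Geom. Dyn. 5 (2011).
\bibitem[Fr]{Fr} D. Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982).
\bibitem[Gh]{Gh} P. Ghosh, \emph{Relative hyperbolicity of free-by-cyclic extensions}, Compos. Math. 159 (2023); arXiv:1802.08570.
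\bibitem[H1]{H1} A. Hadari, \emph{Every infinite order mapping class has an infinite order action on the homology of some finite cover}, arXiv:1508.01555.
\bibitem[H2]{H2} A. Hadari, \emph{Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers}, Geom. Topol. 24 (2020).
\bibitem[HW]{HW} M. Hagen and D. Wise, \emph{Cubulating hyperbolic free-by-cyclic groups: the general case}, Geom. Funct. Anal. 25 (2015).
\bibitem[Hag]{Hag} F. Haglund, \emph{Isometries of CAT(0) cube complexes are semi-simple}, Ann. Math. Qu\'e. 47 (2023).
\bibitem[HM]{HM} M. Handel and L. Mosher, \emph{Subgroup decomposition in $\Out(F_n)$}, Mem. Amer. Math. Soc. 264 (2020).
\bibitem[Ho]{Ho} J. Howie, \emph{Free subgroups in groups of small deficiency}, J. Group Theory 1 (1998).
\bibitem[JG]{JG} B. Jiang and J. Guo, \emph{Fixed points of surface diffeomorphisms}, Pacific J. Math. 160 (1993).
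\bibitem[K]{K} T. Koberda, \emph{The action of mapping classes on nilpotent covers of surfaces}, arXiv:1110.3743.
\bibitem[Li]{Li} Y. Liu, \emph{Virtual homological spectral radii for automorphisms of surfaces}, J. Amer. Math. Soc. 33 (2020).
\bibitem[Mc]{Mc} C. McMullen, \emph{Entropy on Riemann surfaces and the Jacobians of finite covers}, Comment. Math. Helv. 88 (2013).
\bibitem[Os]{Os} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).
\bibitem[Su]{Su} H. Sun, \emph{Virtual homological spectral radius and mapping torus of pseudo-Anosov maps}, Proc. Amer. Math. Soc. 145 (2017).
\end{thebibliography}
\end{document}
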